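\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\gb}{\beta}
\newcommand{\gd}{\delta}
\newcommand{\gep}{\varepsilon}
\newcommand{\gk}{\kappa}
\newcommand{\gL}{\Lambda}
\newcommand{\cW}{\mathcal W}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cc}{\mathfrak c}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\diam}{diam}

\title[The Harris bound is never attained]{The Harris bound is never attained in random-bond ferromagnets: correlation length and smoothing of the interface tension}
\author{Claude}
\date{Autonomous unpublished manuscript}

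\begin{document}

\begin{abstract}
We study Ising, Potts and random-cluster models on $\Z^d$ with bounded i.i.d.\ ferromagnetic couplings. At distance $\gd$ from the critical point, finite-size correlation lengths of such systems are known to be at least of order $\gd^{-2/d}$. This leaves undecided the marginal case of the Harris criterion, in which the pure system has exactly that order. The main example is the planar Ising model. We show that the bound is never attained.
(1) For every $d\ge2$, every $q\ge1$ and every non-constant law of the couplings, a finite-size correlation length is at least of order $\gd^{-2/d}(\log\log\frac1\gd)^{1/d}$ on most scales.
(2) For the planar Ising model the same bound holds for the true correlation length of the averaged two-point function, and the averaged interface tension is $O\big(\gd(\log\log\frac1\gd)^{-1/2}\big)$ on most scales, whereas it is linear in $\gd$ for the pure model. Bond disorder of any strength, dilution included, therefore changes the critical behavior found by Onsager.
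\end{abstract}

\maketitle

\section{Model and results}

\subsection{Random-bond ferromagnets}

Fix $d\ge2$ and $q\ge1$. On a finite graph with couplings $\gk_e\in[0,\infty]$, the random-cluster measure is
\begin{equation}
\phi_{\gk}(\omega)\ \propto\ q^{k(\omega)}\prod_e(1-e^{-2\gk_e})^{\omega_e}(e^{-2\gk_e})^{1-\omega_e},
\end{equation}
where $\omega_e=1$ if $e$ is open, $\omega_e=0$ if $e$ is closed, and $k(\omega)$ is the number of clusters. For integer $q$ it represents the Potts model. For $q=2$ it represents the Ising model with weight $\exp(\sum\gk_{xy}\sigma_x\sigma_y)$. We use freely the FKG inequality, monotonicity in the couplings and in the boundary condition, the domain Markov property and planar duality, see \cite{Gri}. We write $\gL_n=[-n,n]^d\cap\Z^d$ and $\partial\gL_n=\gL_n\setminus\gL_{n-1}$.

The disorder is an i.i.d.\ family $J=(J_e)$ of law $\P$. Throughout the paper we assume only that
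\begin{equation}\label{hyp}
J_e\in[0,1],\qquad J_e\text{ is not constant},\qquad \P(J_e>0)>p_c(\Z^d),
\end{equation}
where $p_c$ is the bond percolation threshold. At inverse temperature $\gb$ the couplings are $\gk=\gb J$. The critical point $\gb_c$ is the infimum of the $\gb$ for which the wired infinite-volume measure has an infinite cluster. Comparison with Bernoulli percolation gives $0<\gb_c<\infty$.

For the planar Ising model ($d=q=2$) we consider the correlation length, for $\gb<\gb_c$, and the interface tension, for $\gb>\gb_c$:
\begin{equation}\label{xitau}
\frac1{\xi(\gb)}:=\lim_{m\to\infty}\frac{-1}m\log\E\langle\sigma_0\sigma_{(m,0)}\rangle^+_{\gb J},\qquad
\tau(\gb):=\limsup_{m\to\infty}\frac{-1}{2m}\log\E\Big[\frac{Z^{\pm}_m}{Z^+_m}\Big].
\end{equation}
The first limit exists by superadditivity. In the second, $Z_m^+$ is the partition function in $\gL_m$ with plus boundary condition. For $Z_m^\pm$ the boundary spins are $+$ strictly above the horizontal axis and $-$ elsewhere.

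\subsection{The pure planar model}

When $J\equiv1$, both $1/\xi$ and $\tau$ equal $|2\gb+\log\tanh\gb|$ in their respective phases \cite{Ons}. Hence
\begin{equation}\label{pure}
\xi(\gb_c-\gd)\sim\frac1{4\gd},\qquad \tau(\gb_c+\gd)\sim4\gd\qquad\text{as }\gd\downarrow0 .
\end{equation}
The interface tension is a free energy which vanishes in one phase and is positive in the other, like that of a pinning model. By \eqref{pure} its derivative jumps at $\gb_c$.

\subsection{The Harris criterion and its marginal case}

Harris \cite{Har} argued that a transition with correlation length exponent $\nu$ is unstable under weak disorder if $\nu<2/d$ and stable if $\nu>2/d$. Chayes, Chayes, Fisher and Spencer \cite{CCFS1,CCFS2} gave a rigorous form to the first half: in a disordered system, correlation lengths defined by finite-size criteria are at least of order $\gd^{-2/d}$. The smoothing inequalities $\textsc{f}\le C\gd^2$ of Giacomin and Toninelli \cite{GT} for renewal pinning, and of Berger and Lacoin \cite{BL} for random walk pinning, are the case $d=1$ of this bound, with $1/\textsc{f}$ as the length. The rounding theorem of Aizenman and Wehr \cite{AW} belongs to the same family.

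These inequalities cannot distinguish the disordered system from the pure one when $\nu=2/d$. This happens for the three-dimensional walk in \cite{BL}. By \eqref{pure} it also happens for the planar Ising model, the standard test case of the criterion. There Dotsenko and Dotsenko \cite{DD} predicted that $\xi$ is of order $\gd^{-1}(\log\frac1\gd)^{1/2}$.

The rigorous results on this model that we are aware of concern special or weak disorder. Chayes and Shtengel \cite{CS} proved that at a self-dual point the magnetization vanishes and the susceptibility diverges. Mahfouf \cite{Mah} proved conformal invariance for disorder that vanishes with the mesh. Two recent preprints treat a small fixed disorder. The first \cite{OA1} proves convergence of interfaces to SLE$_3$. The second \cite{OA2} obtains, for a symmetric two-valued law and under stated reference estimates, a logarithmic growth of the relative second moment of the critical spin correlation. The results below need no smallness and no symmetry of the law.

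\subsection{A strict form of the Harris bound}

In general dimension we use a finite-size length, as in \cite{CCFS1,CCFS2}. It is the scale beyond which a sample shows its phase and a local modification is screened by its surroundings.

Let $\T_n=(\Z/n\Z)^d$ and let $\cW$ be the event that some open cycle of $\T_n$ is not contractible. Set $w_n(\gb):=\E[\phi_{\gb J}(\cW)]$.

Let $\cP_n$ be the partition of $\partial\gL_{2n}$ given by the open paths inside $\gL_{2n}$. Consider the total variation distance between the two laws of $\cP_n$ obtained by setting all couplings in $\gL_n$ to $\infty$ and to $0$. Let $\pi_n(\gk)$ be the supremum of this distance over all tori of side at least $8n$ and all choices of couplings outside $\gL_{2n}$. It depends only on the couplings in $\gL_{2n}$, and it is a variant of the mixing rate of \cite{DM}. For $q=1$ it is at most the probability that two distinct clusters cross the annulus. For $d=2$ it is bounded by the usual primal and dual crossing probabilities (Lemma \ref{planar}).

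For $\gep>0$ and $\gb\ne\gb_c$, let $L_\gep(\gb)\in[1,\infty]$ be the least $n_0$ such that for all $n\ge n_0$
\begin{equation}
\E[\pi_n(\gb J)]\le\gep\qquad\text{and}\qquad |w_n(\gb)-\mathbf 1_{\{\gb>\gb_c\}}|\le\gep .
\end{equation}
We say that a statement about $\gd$ holds \emph{outside a fraction $\theta$ of the scales} if
\[
\limsup_{m\to\infty}\frac1m\,\#\{1\le j\le m:\ \text{the statement fails for }\gd=2^{-j}\}\le\theta .
\]

\begin{theorem}\label{general}
Let $d\ge2$, $q\ge1$ and assume \eqref{hyp}. For every $\theta\in(0,1)$ there are $\gep,c>0$ such that
\begin{equation}\label{eqgeneral}
\max\big\{L_\gep(\gb_c-\gd),\,L_\gep(\gb_c+\gd)\big\}\ \ge\ c\,\gd^{-2/d}\Big(\log\log\frac1\gd\Big)^{1/d}
\end{equation}
outside a fraction $\theta$ of the scales.
\end{theorem}

The argument of \cite{CCFS1} works at a single scale and applies to any event. It cannot be improved in that generality, as one sees from the event that the mean coupling in a box exceeds a threshold. The gain in \eqref{eqgeneral} comes from comparing many scales.

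Suppose that the length is of order $\gd^{-2/d}$. The probability of $\cW$ in a large torus is then a function of the disorder with a non-negligible linear part. Its variance is bounded, so at most scales $r$ its response to the mean coupling in a box of side $r$ is linear over very many standard deviations. On the other hand, a bounded number of standard deviations makes the box off-critical. The box is then screened and the response saturates. These two conclusions are incompatible. Playing a linear response against an a priori bound is the idea of \cite{AW}. Here the a priori bound is supplied by the assumed scaling law itself.

\subsection{The planar Ising model}

In this case the finite-size length can be replaced by the quantities \eqref{xitau}, and each phase can be treated separately.

\begin{theorem}\label{ising}
Let $d=q=2$ and assume \eqref{hyp}. For every $\theta\in(0,1)$ there is $c>0$ such that each of the inequalities
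\begin{equation}
\xi(\gb_c-\gd)\ \ge\ \frac c\gd\sqrt{\log\log\tfrac1\gd},\qquad\qquad
\tau(\gb_c+\gd)\ \le\ \frac{\gd}{c\sqrt{\log\log\frac1\gd}}
\end{equation}
holds outside a fraction $\theta$ of the scales. In particular
\[
\limsup_{\gd\downarrow0}\ \gd\,\xi(\gb_c-\gd)=\infty,\qquad \liminf_{\gd\downarrow0}\ \frac{\tau(\gb_c+\gd)}\gd=0 .
\]
\end{theorem}

Thus both laws in \eqref{pure} fail, even up to constants, as soon as the couplings are random.

\begin{rem}\rm
Theorem \ref{ising} is weaker than the prediction of \cite{DD}. The correction is $\sqrt{\log\log}$ instead of $\sqrt{\log}$, and it is obtained on most scales instead of all. It concerns the averaged quantities \eqref{xitau}, and we make no claim about their almost sure analogues or about the specific heat. Theorem \ref{general} is only a lower bound: we do not prove that $L_\gep$ is finite.
\end{rem}

\medskip
The proofs are arranged as follows.
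\begin{itemize}
\item Section \ref{secgeneral} contains the multiscale argument and proves Theorem \ref{general}.
\item Section \ref{secising} proves Theorem \ref{ising}, using crossing estimates.
\item The Appendix proves these crossing estimates.
\end{itemize}
Unnumbered constants $c,C$ may change from line to line. Outside the Appendix they may depend on $d$, $q$ and $\P$.

\section{Proof of Theorem \ref{general}}\label{secgeneral}

Fix $N=2^\ell$ and $\gb\in[\gb_c/2,2\gb_c]$. We work on $\T_N$ and set $X(\gk):=\phi_\gk(\cW)$. This function is increasing, and it is evaluated at $\gk=\gb J$ unless stated otherwise.

Let $B_r(z)$ be the set of edges of $z+\gL_r$. Let $X^1_{r,z}$ and $X^0_{r,z}$ be the values of $X$ when the couplings of $B_r(z)$ are set to $\infty$ and to $0$. For a set of edges $U$, let $\E_{t,U}$ be the expectation under which the law of each $J_e$, $e\in U$, is reweighted by $e^{tJ_e}$. For $r\le N/8$ define
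\begin{gather*}
O_{r,z}:=X^1_{r,z}-X^0_{r,z},\qquad S(r):=\sum_{z\in\T_N}\E[O_{r,z}],\qquad I:=\sum_e\E[\partial_eX],\\
R(t,r):=\sum_{z\in\T_N}\big(\E_{t,B_r(z)}[X]-\E_{-t,B_r(z)}[X]\big),
\end{gather*}
where $\partial_e=\partial/\partial\gk_e$. The function $S$ increases with $r$, and $R$ increases with $t$. We have $X^0_{r,z}\le X\le X^1_{r,z}$, and these two bounds do not depend on the couplings of $B_r(z)$. Therefore
\begin{equation}\label{RS}
R(t,r)\le S(r)\qquad\text{for every }t\ge0 .
\end{equation}
Also $w_N'(\gb)\le I$, because $J_e\le1$.

As a function of one coupling, $X=(u+u'y)/(v+v'y)$ with $y=e^{2\gk_e}-1$ and $v\ge v'>0$. It follows that $|\partial_e^2X|\le2\partial_eX$. So $\partial_eX$ changes by a bounded factor when $\gk_e$ varies in $[0,2\gb_c]$. This has two consequences. First,
\begin{equation}\label{S1}
S(1)\ge cI .
\end{equation}
Second, take $\gk_e=bJ_e$ with $b\in[\gb_c/2,2\gb_c]$, freeze the other couplings, and write the covariance using two independent copies of $J_e$. For $|t|\le1$ this gives
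\begin{equation}\label{cov}
c\max_{J_e\in[0,1]}\partial_eX\ \le\ \Cov_{t,\{e\}}(X,J_e)\ \le\ C\min_{J_e\in[0,1]}\partial_eX .
\end{equation}

The first lemma says that the response of $X$ to a tilt saturates once the tilted box is screened. A similar comparison between tilting and shifting the disorder is used in \cite{CdH}.

\begin{lemma}\label{saturation}
There is $C_1$ such that the following holds. Let $r\le N/32$, let $\gb'\in[\gb_c/2,2\gb_c]$ and let $t$ satisfy $C_1|\gb'-\gb|\le\min(t,1)$. Set $\gep:=\E[\pi_{2r}(\gb'J)]$. Then
\begin{align}
\E_{-t,B_{4r}(z)}[X]&\le\E[X^0_{2r,z}]+\gep\,\E[O_{4r,z}]\qquad\text{if }\gb'\le\gb,\label{satminus}\\
\E_{t,B_{4r}(z)}[X]&\ge\E[X^1_{2r,z}]-\gep\,\E[O_{4r,z}]\qquad\text{if }\gb'\ge\gb.\label{satplus}
\end{align}
\end{lemma}

\begin{proof}
We take $z=0$, drop it from the notation, and put $U=B_{4r}$. We prove \eqref{satminus}. The proof of \eqref{satplus} is symmetric.

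Let $X^{(b)}$ be $X$ evaluated at the couplings $bJ_e$ on $U$ and $\gb J_e$ elsewhere. Set $h(b,s):=\E_{s,U}[X^{(b)}]$. By \eqref{cov}, for $|s|\le1$,
\[
0\le\partial_bh\le\sum_{e\in U}\E_{s,U}[\partial_eX^{(b)}]\le C_1\sum_{e\in U}\Cov_{s,U}(X^{(b)},J_e)=C_1\partial_sh .
\]
Hence $s\mapsto h(\gb'+s,-C_1s)$ is non-increasing on $[0,\gb-\gb']$, and
\begin{equation}\label{tiltshift}
\E_{-t,U}[X]\le\E[X^{(\gb')}].
\end{equation}

Two paths in $\gL_{4r}$ with the same endpoints are homotopic. So the probability of $\cW$ given the state of the edges of $U$ is a function of the partition $\cP_{2r}$. This function does not involve the couplings of $U$, and it takes values in $[X^0_{4r},X^1_{4r}]$. Thus changing the couplings of $B_{2r}$ from $0$ to $\infty$ changes $X^{(\gb')}$ by at most $\pi_{2r}(\gb'J)\,O_{4r}$. Since $X$ is increasing and $\gb'\le\gb$,
\[
X^{(\gb')}\le X^0_{2r}+\pi_{2r}(\gb'J)\,O_{4r}.
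\]
The two factors in the last term are independent. Together with \eqref{tiltshift} this gives \eqref{satminus}.
\end{proof}

The second lemma says that the response is linear, unless $X$ has some variance at the scale of the box. Let $X=\sum_AX_A$ be the Hoeffding decomposition of $X$ with respect to $J$. The sum is over sets of edges, $X_A$ depends only on $(J_e)_{e\in A}$, and its average over any one of these variables is zero. Let $\diam A$ be the $\ell^\infty$ diameter of the set of endpoints of $A$, and set
\[
V(s,s'):=\sum_{s<\diam A\le s'}\E[X_A^2].
\]
By orthogonality $\sum_A\E[X_A^2]\le1$.

\begin{lemma}\label{linear}
Let $1\le s\le r\le N/8$ and $t>0$ with $t^2s^d\le1$. Put $u:=t^2r^d$. Then
\begin{equation}
c\,t\,r^dI-\mathcal E\ \le\ R(t,r)\ \le\ C\,t\,r^dI+\mathcal E,
\end{equation}
where
\[
\mathcal E:=C(Nr)^{d/2}\Big[u\,(s/r)^{d/2}+e^{Cu}\sqrt{V(s,2r)}\Big].
\]
\end{lemma}

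\begin{proof}
The density of the law tilted by $\pm t$ on $U$ is $\prod_{e\in U}(1+\chi_e)$, where $\chi_e$ is a centered function of $J_e$ and $\E[\chi_e^2]\le Ct^2$. With $\chi_A:=\prod_{e\in A}\chi_e$ we have
\[
\E_{\pm t,U}[X]-\E[X]=\sum_{\emptyset\ne A\subset U}\E[X_A\chi_A].
\]
We take $U=B_r(z)$, sum over $z$, and distinguish three kinds of sets $A$.

$\bullet$ The set $\{e\}$ contributes $\E_{t,\{e\}}[X]-\E_{-t,\{e\}}[X]$ to $R(t,r)$ for each box containing $e$. By \eqref{cov} this difference lies between $ct\,\E[\partial_eX]$ and $Ct\,\E[\partial_eX]$. The number of such boxes is of order $r^d$. This gives the main term.

$\bullet$ Consider the sets with $|A|\ge2$ and $\diam A\le s$. Choosing first one edge of $A$, we find that in a given box
\[
\sum_A\E[\chi_A^2]\le Cr^dt^2\big((1+Ct^2)^{Cs^d}-1\big)\le Cu^2(s/r)^d .
\]
There are $N^d$ boxes, and each $A$ lies in at most $Cr^d$ of them. By the Cauchy--Schwarz inequality over the pairs $(z,A)$, the total contribution is at most $C(Nr)^{d/2}u(s/r)^{d/2}$ in absolute value.

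$\bullet$ The remaining sets satisfy $s<\diam A\le2r$. We argue in the same way, using $\sum_{A\subset U}\E[\chi_A^2]\le(1+Ct^2)^{|U|}\le e^{Cu}$.
\end{proof}

We can now state the multiscale estimate on which both theorems rest. Orthogonality between boxes was used by Garban to bound the influence of a box in percolation \cite[Appendix B]{SS}. We also use orthogonality between scales.

\begin{proposition}\label{core}
For $\theta\in(0,1)$ set $\eta(\theta):=2^{-1-8d/\theta}$. For every $D\ge1$ there is $C_*=C_*(\theta,D)$, independent of $N$ and $\gb$, with the following property. Let $M\ge1$. Suppose that
\begin{equation}\label{H1}
I\ge N^{d/2}/M,
\end{equation}
and that at least $\theta\ell$ of the powers of two $r\le N/32$ satisfy
\begin{equation}\label{H2}
S(r)\le D\,R(Mr^{-d/2},4r)+\eta(\theta)\,S(4r).
\end{equation}
Then $\ell\le\exp(C_*M^2)$.
\end{proposition}

\begin{proof}
Suppose that $\ell>\exp(C_*M^2)$, with $C_*$ large. Then $\ell$ is large, and $S(1)\ge1$ by \eqref{S1} and \eqref{H1}. Let $k:=\lceil\sqrt\ell\rceil$. We first discard some of the powers of two $r\le N/32$.

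Since $S\le N^d$, the product of all the ratios $S(4r)/S(r)$ is at most $N^{2d}$. Each ratio is at least $1$. So at most $\theta\ell/4$ of them exceed $2^{8d/\theta}$.

Next, $\sum_rV(2^{-k}r,8r)\le k+3$. So $V(2^{-k}r,8r)>\ell^{-1/4}$ for at most $(k+3)\ell^{1/4}$ values of $r$. Finally, only $k$ values of $r$ are smaller than $2^k$.

There remains an $r\ge2^k$ for which \eqref{H2} holds, $\eta(\theta)S(4r)\le S(r)/2$, and $V(2^{-k}r,8r)\le\ell^{-1/4}$. For this $r$, by \eqref{RS},
\begin{equation}\label{clash}
R(\lambda Mr^{-d/2},r)\ \le\ S(r)\ \le\ 2D\,R(Mr^{-d/2},4r)\qquad\text{for every }\lambda\ge1 .
\end{equation}

We apply Lemma \ref{linear} to both sides, with $s=2^{-k}r$. For fixed $\lambda$ and $C_*$ large enough its assumptions hold, and both error terms are at most
\[
C(Nr)^{d/2}\big[\lambda^2M^22^{-kd/2}+e^{C\lambda^2M^2}\ell^{-1/8}\big]\le(Nr)^{d/2}\le Mr^{d/2}I .
\]
The last step is \eqref{H1}. Dividing \eqref{clash} by $Mr^{d/2}I$ gives $c\lambda-1\le2D(C+1)$. We choose $\lambda$ so that this is false, and then choose $C_*$.
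\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
Take $\gep:=\eta(\theta/3)/2$, and write $c_0$ for the constant in \eqref{eqgeneral}. Let $\cS$ be the set of $j$ for which \eqref{eqgeneral} fails at $\gd=2^{-j}$. If $\cS$ has upper density larger than $\theta$, there are arbitrarily large $m\in\cS$ with $|\cS\cap[1,m]|\ge\theta m$. Fix such an $m$ and put $\mu:=c_0(\log m)^{1/d}$. We may assume $\mu\ge1$.

Let $r_j$ be the least power of two which is at least $\mu2^{2j/d}$. Then
\[
L_\gep(\gb_c\pm2^{-j})\le r_j\qquad\text{for }j\in\cS\cap[1,m].
\]
Set $N=2^\ell:=r_m$, so that $\ell\sim2m/d$. The function $w_N$ increases by at least $1-2\gep\ge1/2$ on $[\gb_c-2^{-m},\gb_c+2^{-m}]$. We can therefore fix $\gb$ in this interval with
\[
I\ge w_N'(\gb)\ge2^{m-2}\ge cN^{d/2}\mu^{-d/2}.
\]

Let $j\in\cS\cap[C,m-C]$, $r=r_j$ and $t:=C_12^{1-j}\le C\mu^{d/2}r^{-d/2}$. Apply \eqref{satplus} with $\gb'=\gb_c+2^{-j}$ and \eqref{satminus} with $\gb'=\gb_c-2^{-j}$. Subtracting and summing over $z$, we get
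\[
S(r)\le S(2r)\le R(t,4r)+2\gep\,S(4r).
\]
The map $j\mapsto r_j$ is at most $d$-to-one, so this holds for at least $\theta\ell/3$ distinct values of $r$. Proposition \ref{core} applies with $\theta/3$, $D=1$ and $M=C\mu^{d/2}$. It gives
\[
\log\ell\le C(\theta)\,c_0^d\log m .
\]
If $c_0$ is small, this is false for large $m$.
\end{proof}

\section{Proof of Theorem \ref{ising}}\label{secising}

From now on $d=q=2$. A star denotes the corresponding object for the dual model, whose couplings are given by $e^{-2\gk^*_{e^*}}=\tanh\gk_e$.

Let $a_n$ be the probability that an open path joins $\gL_n$ to $\partial\gL_{2n}$ when these two sets are wired together. Let $a_n^*$ be the same probability in the dual model, for the squares of radii $n+\frac12$ and $2n+\frac12$. Whatever the configuration outside, the annulus $\gL_{2n}\setminus\gL_n$ contains an open circuit around $\gL_n$ with probability at least $1-a_n^*$. It contains a dual circuit with probability at least $1-a_n$.

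In the rectangle $[0,w]\times[0,h]$, $w\ge2$, delete the top and bottom rows and wire the left and right sides together. Let $p$ be the probability that an open path joins these sides, and set
\begin{equation}
\cc(w,h):=-\log\E[1-p],\qquad\gamma(n):=\cc(n,10n).
\end{equation}
We need the following crossing estimates, which are proved in the Appendix.

\begin{proposition}\label{rsw}
The following statements hold for all i.i.d.\ couplings in $[0,\infty]$ and all $n\ge2$, with universal constants. They also hold with the primal and dual models exchanged.
\begin{itemize}
\item[(i)] $\E[1-a_n]\ge e^{-4\gamma(n)}$.
\item[(ii)] There is $\gep_0>0$ such that $\gamma(n)\le\gep_0$ implies $\gamma(m)\le C\gamma(n)2^{-m/(2n)}$ for all $m\ge n$.
\item[(iii)] For every $\gep>0$ there is $A(\gep)$ such that $n\ge A(\gep)$ and $\gamma(n)>\gep$ imply $\gamma^*(n)\le A(\gep)$.
\end{itemize}
\end{proposition}

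The next lemma bounds the screening probability. It also shows that opening and closing a box have comparable effects, which is what allows us to work on one side of $\gb_c$.

\begin{lemma}\label{planar}
We have $\pi_n\le\min(a_n,a_n^*)$. Moreover, for $2\le r\le N/16$,
\begin{equation}\label{oneside}
\E[X-X^0_{2r,z}]\ge e^{-4\gamma^*(r)}\E[O_{r,z}],\qquad \E[X^1_{2r,z}-X]\ge e^{-4\gamma(r)}\E[O_{r,z}].
\end{equation}
\end{lemma}

\begin{proof}
Couple the two measures in the definition of $\pi_n$ monotonically, revealing edges one at a time. Explore the cluster of $\gL_n$ in the larger configuration. If it does not reach $\partial\gL_{2n}$, its boundary edges are closed in both configurations. The two conditional laws outside it then coincide, and the two partitions can be made equal. Hence $\pi_n\le a_n$. Exploring instead up to the innermost open circuit of the smaller configuration in the annulus gives $\pi_n\le a_n^*$.

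For \eqref{oneside} take $z=0$. Condition on the innermost open circuit around $\gL_r$ in $\gL_{2r}\setminus\gL_r$, if there is one. The probability of $\cW$ is then the same as if all edges on or inside this circuit were open, so it is at least $X^1_r$. If there is no circuit, it is at least $X^0_{2r}$. Thus
\[
X-X^0_{2r}\ge(1-a_r^*)(X^1_r-X^0_{2r}).
\]
Given the couplings outside $B_{2r}$, both factors are increasing in the remaining ones. The first inequality follows from the Harris inequality for $\P$, Proposition \ref{rsw}(i) and $X^1_r-X^0_{2r}\ge O_r$.

If the cluster of $\gL_r$ does not reach $\partial\gL_{2r}$, then given this cluster the probability of $\cW$ is at most $X^0_r$. Hence $X^1_{2r}-X\ge(1-a_r)(X^1_{2r}-X^0_r)$. Both factors are now decreasing, and we conclude in the same way.
\end{proof}

\begin{lemma}\label{chains}
For all $n\ge2$,
\begin{equation}\label{chain1}
\frac1\xi\le\frac{2\gamma^*(n)}n,\qquad\qquad\tau\le\frac{2\gamma(n)}n,
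\end{equation}
\begin{equation}\label{chain2}
e^{-32\gamma^*(n)}\le w_{16n}\le1-e^{-64\gamma(n)} .
\end{equation}
At $\gb=\gb_c$ we have $\min(\gamma(n),\gamma^*(n))\ge\gep_0$ for all $n\ge2$.
\end{lemma}

\begin{proof}
Consider translates of $\gL_{2n}\setminus\gL_n$ placed along an axis with spacing $2n$. Circuits in two consecutive annuli must meet, because their interiors overlap and neither contains the other. By the FKG inequality, the Harris inequality and Proposition \ref{rsw}(i), $k$ such annuli all contain open circuits with averaged probability at least $e^{-4k\gamma^*(n)}$. For dual circuits the bound is $e^{-4k\gamma(n)}$.

To join $0$ to $(m,0)$ we use $m/(2n)+O(1)$ open circuits, and we open all edges within distance $6n$ of the two endpoints. This last requirement costs a positive factor independent of $m$. The bound on $\xi$ follows.

The ratio $Z_m^\pm/Z_m^+$ is the wired probability that no open path joins the plus part of the boundary to the minus part (edges between boundary spins play no role). We realize this event with $m/n+O(1)$ dual circuits, closing all edges within distance $6n$ of $(\pm m,0)$. The bound on $\tau$ follows.

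On $\T_{16n}$, a closed chain of $8$ open circuits implies $\cW$. A horizontal and a vertical chain of $8$ dual circuits each exclude it. This gives \eqref{chain2}.

Suppose that $\gamma(n)<\gep_0$ at $\gb_c$. By continuity this holds at some $\gb>\gb_c$. Then $\E[a_m]\to0$ by Proposition \ref{rsw}(i)--(ii), so there is no infinite cluster at $\gb$, a contradiction.

Suppose that $\gamma^*(n)<\gep_0$ at $\gb_c$. Then $\E[a_m^*]$ decays exponentially at some $\gb<\gb_c$. A dual circuit around $\gL_m$ passes next to $(k,0)$ for some $k\ge m$, and crosses the annulus of inner radius $\lfloor k/4\rfloor$ centered there. For large $m$ the sum over $k$ of these averaged probabilities is less than $1$. So there is an infinite cluster at $\gb$, again a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ising}]
By Lemma \ref{chains} and Proposition \ref{rsw}(iii), both $\gamma(n)$ and $\gamma^*(n)$ are bounded at $\gb_c$ for large $n$. By \eqref{chain2} there is $c_1>0$ such that
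\begin{equation}\label{wc}
2c_1\le w_N(\gb_c)\le1-2c_1\qquad\text{for all large }N=2^\ell .
\end{equation}
Combining Proposition \ref{rsw}(iii) with \eqref{chain1}, we also have, for every $\gep>0$,
\begin{equation}\label{beyond}
n>A(\gep)(1+2\xi)\ \Rightarrow\ \gamma(n)\le\gep,\qquad n>A(\gep)(1+2/\tau)\ \Rightarrow\ \gamma^*(n)\le\gep .
\end{equation}

\textbf{The correlation length.}
Write $c_0$ for the constant in the theorem. Let $\cS$ be the set of $j$ for which the bound on $\xi$ fails at $\gd=2^{-j}$. Suppose that there are arbitrarily large $m\in\cS$ with $|\cS\cap[1,m]|\ge\theta m$. For such an $m$ let $\mu\ge1$ be a power of two in $[c_0\sqrt{\log m},2c_0\sqrt{\log m}]$. Then
\begin{equation}\label{short}
\xi(\gb_c-2^{-j})\le\mu2^j\qquad\text{for }j\in\cS\cap[1,m].
\end{equation}

Set $N=2^\ell:=C_2\mu2^m$, where $C_2$ is a large fixed power of two. By \eqref{short}, \eqref{beyond} and \eqref{chain2}, $w_N(\gb_c-2^{-m})\le c_1$. Apply the mean value theorem between $\gb_c$ and a point where $w_N=c_1$, and use \eqref{wc}. We obtain $\gb\in[\gb_c-2^{-m},\gb_c]$ with
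\begin{equation}\label{working}
w_N(\gb)\ge c_1,\qquad I\ge c_12^m=\frac{c_1N}{C_2\mu}.
\end{equation}

At this $\gb$ we have $\gamma(N/16)\ge c_1/64$ by \eqref{chain2}. By Proposition \ref{rsw}(ii), $\gamma(r)$ is then bounded below by a positive constant for all $2\le r\le N/16$. By Proposition \ref{rsw}(iii) there is a constant $D$, independent of $\theta$, such that
\begin{equation}\label{D}
e^{4\gamma^*(r)}\le D\qquad\text{for }C\le r\le N/16 .
\end{equation}

Let $\gep:=\eta(\theta/2)/D$. For $j\in\cS$ set $r:=C_3\mu2^j$, where $C_3=C_3(\theta)$ is a large power of two. We keep the $j$ in $[C(\theta),m-C(\theta)]$, so that Lemma \ref{saturation} and \eqref{D} apply. At $\gb':=\gb_c-2^{-j}$ we have, by Lemma \ref{planar}, Proposition \ref{rsw}(i) and \eqref{beyond},
\[
\E[\pi_{2r}]\le\E[a_{2r}]\le4\gamma(2r)\le\gep .
\]
Put $t:=C_12^{-j}=C_1C_3\mu/r$. By \eqref{oneside}, \eqref{D} and \eqref{satminus},
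\[
D^{-1}\E[O_{r,z}]\le\E[X-X^0_{2r,z}]\le\E[X]-\E_{-t,B_{4r}(z)}[X]+\gep\,\E[O_{4r,z}].
\]
Since $\E[X]\le\E_{t,B_{4r}(z)}[X]$, summing over $z$ gives
\[
S(r)\le D\,R(t,4r)+\eta(\theta/2)\,S(4r).
\]
As $\ell\sim m$, this holds for at least $\theta\ell/2$ powers of two. In view of \eqref{working}, Proposition \ref{core} applies with $M=C(\theta)\mu$. It gives $\log\ell\le C(\theta)c_0^2\log m$, which is false for small $c_0$ and large $m$.

\textbf{The interface tension.}
Now \eqref{short} is replaced by $1/\tau(\gb_c+2^{-j})\le\mu2^j$. By \eqref{beyond} and \eqref{chain2}, $w_N(\gb_c+2^{-m})\ge1-c_1$. So there is $\gb\in[\gb_c,\gb_c+2^{-m}]$ with $w_N(\gb)\le1-c_1$ and $I\ge c_12^m$. At this $\gb$ we have $\gamma^*(N/16)\ge c_1/32$, and hence $e^{4\gamma(r)}\le D$ for $C\le r\le N/16$. At $\gb'=\gb_c+2^{-j}$ we have $\E[\pi_{2r}]\le\E[a^*_{2r}]\le\gep$. The second inequality in \eqref{oneside} and \eqref{satplus} give
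\[
D^{-1}\E[O_{r,z}]\le\E[X^1_{2r,z}-X]\le\E_{t,B_{4r}(z)}[X]-\E[X]+\gep\,\E[O_{4r,z}].
\]
Proposition \ref{core} yields the same contradiction.
\end{proof}

\appendix

\section{The crossing estimates}

We prove Proposition \ref{rsw}. The averaged measure has no domain Markov property, so we do not condition on paths. We work with an effective coupling between two sets of spins, and we glue crossings by factorizing partition functions. The choice of scales follows Tassion's argument for Voronoi percolation \cite{Tas}, which was adapted to effective resistances in \cite{BDG}.

All constants here are universal. Deterministic inequalities are proved for couplings in $(0,\infty)$ and extend to $[0,\infty]$ by continuity.

\subsection{Effective couplings}

Let $A,B$ be disjoint sets of vertices of a finite graph $G$. Let $Z^{++}$ and $Z^{+-}$ be the Ising partition functions with the indicated constant spins on $A$ and $B$. Set
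\[
K_G(A,B):=\log\frac{Z^{++}}{Z^{+-}},\qquad \cc_G(A,B):=-\log\E\big[e^{-K_G(A,B)}\big].
\]
We call $\cc_G(A,B)$ the \emph{cost}. The number $1-e^{-K_G(A,B)}$ is the probability that an open path joins $A$ to $B$ when $A\cup B$ is wired. In particular $K$ increases with the couplings and with $G$, $A$ and $B$.

By the Harris inequality, a bound $K\le\sum n_iK_i$ with positive integers $n_i$ implies $\cc\le\sum n_i\cc_i$. We use this without further mention.

Let $G_i$ be edge-disjoint subgraphs of $G$ with terminals $A_i,B_i$. Suppose that each path from $A$ to $B$ contains, for every $i$, a path from $A_i$ to $B_i$ in $G_i$. Suppose also that $G_i$ meets $A\cup B$ and the other edges of $G$ only in $A_i\cup B_i$. Comparison of boundary conditions gives
\begin{equation}\label{series}
1-e^{-K_G(A,B)}\le\prod_i\big(1-e^{-K_{G_i}(A_i,B_i)}\big).
\end{equation}
By independence the same holds for the costs.

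The property specific to the Ising model is the following theorem of Ding, Song and Sun \cite[Theorem 1.1]{DSS}. On a finite ferromagnetic graph, let $\langle\cdot\rangle_g^\pm$ be the measure with an arbitrary real external field $g=(g_x)$ and with spins $\pm$ on a set $B$. Then for every vertex $o\notin B$,
\begin{equation}\label{dss}
\langle\sigma_o\rangle^+_g-\langle\sigma_o\rangle^-_g\le\langle\sigma_o\rangle^+_0-\langle\sigma_o\rangle^-_0 .
\end{equation}

\begin{lemma}\label{factor}
Let $A,B,F$ be disjoint, and fix arbitrary spins on $F$. Let $Z(u,v)$ be the partition function with spin configurations $u$ on $A$ and $v$ on $B$. Then
\begin{equation}\label{eqfactor}
1\le\frac{Z(u,v)\,Z(+,+)}{Z(u,+)\,Z(+,v)}\le e^{2K_{G\setminus F}(A,B)} .
\end{equation}
Moreover, for disjoint sets of vertices,
\begin{align}
K_G(A,B\cup B')&\le K_{G\setminus B'}(A,B)+K_{G\setminus B}(A,B'),\label{sub}\\
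K_G(A,B)&\le K_{G\setminus U}(A,B)+K_{G\setminus V}(A,B)+2K_{G\setminus(A\cup B)}(U,V).\label{twocuts}
\end{align}
\end{lemma}

\begin{proof}
Regard the entries of $u$ and $v$ as real parameters. By the FKG inequality, $\partial_{u_x}\partial_{v_y}\log Z\ge0$. So the logarithm of the ratio in \eqref{eqfactor} lies between $0$ and its value $\Delta$ at $u\equiv v\equiv-1$.

Contract $A$ to a vertex $o$, and view the spins of $F$ as a field on $G\setminus F$. The effective fields at $o$ under the two conditions $\pm$ on $B$ differ by $\Delta/2$. Choose $g_o$ so that they are opposite. Then \eqref{dss} reads $2\tanh(\Delta/4)\le2\tanh(K_{G\setminus F}(A,B)/2)$. This proves \eqref{eqfactor}.

For a function $f$ of two signs, call $\log\frac{f(+,+)f(-,-)}{f(+,-)f(-,+)}$ its cross ratio. The quantity $2K_G(A,B\cup B')$ is the sum of two cross ratios: that for $(A,B)$ with $B'$ fixed to $+$, and that for $(A,B')$ with $B$ fixed to $-$. Hence \eqref{sub} follows from \eqref{eqfactor}.

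For \eqref{twocuts}, fix constant spins $a$ on $A$ and $b$ on $B$. Apply \eqref{eqfactor} to the pair $(U,V)$ and sum over the spins of $U$ and $V$. This gives
\[
Z^{ab}=\frac{Z^{ab}(\sigma_U\equiv+)\,Z^{ab}(\sigma_V\equiv+)}{Z^{ab}(\sigma_{U\cup V}\equiv+)}\,e^{\vartheta_{ab}},\qquad 0\le\vartheta_{ab}\le2K_{G\setminus(A\cup B)}(U,V).
\]
Now take the cross ratio in $(a,b)$. Use the upper bound in \eqref{eqfactor} for the two factors in the numerator, and the lower bound for the denominator.
\end{proof}

\subsection{Rectangles and arms}

For a rectangle $Q$ and disjoint $A,B\subset\partial Q$, we compute $K_Q(A,B)$ after deleting the other boundary vertices and all edges along $\partial Q$. Then $\cc(w,h)$ is the cost between the left and right sides of $[0,w]\times[0,h]$. It increases with $h$, and by \eqref{series} it decreases with $w$.

Let $Q^*$ be the dual rectangle obtained by moving each side of $Q$ outward by $\frac12$. Let $A,B$ be disjoint arcs of $\partial Q$. Let $A^*,B^*$ be the arcs of $\partial Q^*$ which face the two stretches of edges of $\partial Q$ between them. Kramers--Wannier duality gives $e^{-K}=\tanh(K^*_{Q^*}(A^*,B^*)/2)$, where $K$ is computed in $Q$ with nothing deleted. Deleting decreases $K$, and $x\mapsto(1-x)/(1+x)$ is convex. By Jensen's inequality,
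\begin{equation}\label{dual}
\cc_Q(A,B)\le-\log\tanh\big(\cc^*_{Q^*}(A^*,B^*)/2\big).
\end{equation}

Apply \eqref{twocuts} in $[0,w]\times[0,w+2s]$, taking for $U$ and $V$ the interior vertices of the rows at heights $s$ and $s+w$. Deleting one of these rows leaves two rectangles of height at most $w+s$, whose effective couplings add. Hence
\[
\cc(w,w+2s)\le4\cc(w,w+s)+2\cc(w,w)\le6\cc(w,w+s).
\]
By iteration,
\begin{equation}\label{aspect}
\cc(w,H)\le C(\lambda)\,\cc(w,h)\qquad\text{if }h\ge\tfrac76w\text{ and }H\le\lambda w .
\end{equation}
In particular
\begin{equation}\label{nearby}
\gamma(m)\le C(\lambda)\,\gamma(n)\qquad\text{for }n\le m\le\lambda n .
\end{equation}

\begin{proof}[Proof of Proposition \ref{rsw}(i) and (ii)]
Split the outer boundary of the annulus into its four sides and use \eqref{sub}. By \eqref{series}, each of the four costs is at most that of crossing an $n\times(4n+1)$ rectangle in the short direction. This proves (i), for the primal and for the dual annulus.

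Cutting a rectangle in two, \eqref{series} and \eqref{aspect} give
\[
1-e^{-\gamma(2n)}\le\big(1-e^{-\cc(n,20n)}\big)^2\le C\gamma(n)^2 .
\]
So $\gamma(2n)\le C\gamma(n)^2$ when $\gamma(n)$ is small. If $\gep_0$ is small enough and $\gamma(n)\le\gep_0$, then $\gamma(2^kn)\le2^{1-2^k}\gamma(n)$ for all $k$. Now (ii) follows from \eqref{nearby}.
\end{proof}

For integers $0\le\alpha<n$ let $I_\alpha:=[-\alpha,\alpha]\times\{0\}$. Let $\zeta(\alpha,n)$ be the cost, in $[-n,n]\times[0,n]$, between $I_\alpha$ and the union of the left, top and right sides. It increases with $\alpha$ and decreases with $n$. Covering a segment by translates of $I_\alpha$ and using \eqref{sub} and \eqref{series}, we get, for $\alpha'\le n$,
\begin{equation}\label{cover}
\zeta(\alpha',2n)\le\Big\lceil\frac{2\alpha'+1}{2\alpha+1}\Big\rceil\zeta(\alpha,n),\qquad
\gamma(n)\le\Big\lceil\frac{10n}{2\alpha+1}\Big\rceil\zeta(\alpha,n).
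\end{equation}
Let $\mathcal M$ be a set of integers in $[\max(\alpha,2),n/2]$, any two of which differ by a factor at least $2$. By \eqref{series} and (i),
\begin{equation}\label{onearm}
1-e^{-\zeta(\alpha,n)}\le\prod_{m\in\mathcal M}\big(1-e^{-4\gamma(m)}\big).
\end{equation}

The main step is the following lemma, in which two dual arms are glued into a long dual crossing.

\begin{lemma}\label{glue}
Let $\alpha\ge1$, $n\ge100\alpha$ and $k:=\lfloor n/10\rfloor$. With $\psi(x):=-\log\tanh(x/8)$,
\begin{equation}
\gamma(n)\le C\big[\psi(\zeta^*(\alpha,n))+\zeta(\alpha,2k)\big].
\end{equation}
\end{lemma}

\begin{proof}
Write $\psi$ for $\psi(\zeta^*(\alpha,n))$. For $h\in\{2k,6k\}$ let $Q_h:=[-4k,4k]\times[0,h]$. Let $B_L$ and $B_R$ be the parts of its bottom side to the left and to the right of $I_\alpha$. Let $I^*$ be the arc of $\partial Q_h^*$ facing the edges between $B_L$ and $B_R$.

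By \eqref{series}, the dual cost between $I^*$ and the three other sides of $Q_h^*$ is at least $\zeta^*(\alpha,n)$. By \eqref{sub} and reflection symmetry, either the right side or the right half of the top side has dual cost at least $\zeta^*(\alpha,n)/4$ from $I^*$.

\smallskip
\textbf{First case: for some $h$ it is the right side.}
By \eqref{dual}, the cost in $Q_h$ between $B_R$ and the top side is at most $\psi$. Consider a rectangle of height $h$ and width $8k-2\alpha-2\ge7k$. It has a translate inside $Q_h$ in which the right half of its bottom side lies in $B_R$. The left half is treated by reflection. By \eqref{sub} we get $\cc(6k,7k)\le2\psi$, and \eqref{aspect} concludes.

\smallskip
\textbf{Second case: for both $h$ it is the right half of the top side.}
By \eqref{dual},
\begin{equation}\label{weak}
\cc_{Q_h}\big(B_R\cup\text{right side},\ B_L\cup\text{left side}\cup\text{left half of the top}\big)\le\psi .
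\end{equation}

Consider $[-4k,4k]\times[-5k,5k]$ with the top and bottom rows deleted. Let $Z(a,b)$ be its partition function with spin $a$ on the left side and $b$ on the right side. Let $u$ and $v$ be the spins on the rows at heights $k$ and $-k$. Split them as $u=(u_L,u_I,u_R)$ and $v=(v_L,v_I,v_R)$, where the index $I$ stands for the abscissas in $[-\alpha,\alpha]$. Write $u^+=(u_L,+,u_R)$ and $v^+=(v_L,+,v_R)$.

Let $\mathsf S(a,b,u,v)$ be the partition function of the strip between these two rows, a copy of $Q_{2k}$. Let $\mathsf T(a,b,u)$ and $\mathsf B(a,b,v)$ collect the remaining edges above and below the strip. Then
\[
Z(a,b)=\sum_{u,v}\mathsf T\,\mathsf S\,\mathsf B .
\]
The sums $\mathsf U(a,b,v):=\sum_u\mathsf T\,\mathsf S$ and $\mathsf D(a,b,u):=\sum_v\mathsf S\,\mathsf B$ are partition functions of two copies of $Q_{6k}$, the second one upside down.

Let $\Xi$ be the sum of the following six effective couplings:
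\begin{itemize}
\item the one in \eqref{weak} for the strip, and its mirror image in the horizontal axis;
\item the one in \eqref{weak} for each of the two copies of $Q_{6k}$;
\item in the strip, the one between the sites of $v_I$ and the three other sides, and the same for $u_I$.
\end{itemize}
The first four have cost at most $\psi$. The last two have cost at most $\zeta(\alpha,2k)$. We write $F\approx F'$ if $|\log(F/F')|\le C\,\Xi$ for all values of the spins.

We use \eqref{eqfactor} three times in the strip. We first separate $v_I$ from $(a,b,u)$, then $u_I$ from $(a,b,v)$, and finally $(a,u_L,v_L)$ from $(b,u_R,v_R)$. By \eqref{sub}, the effective coupling in this last step is at most the sum of the first two terms of $\Xi$. We obtain positive functions $f,g,m_L,m_R$ with
\begin{equation}\label{strip}
\mathsf S(a,b,u,v)\approx f(u)\,g(v)\,m_L(a,u_L,v_L)\,m_R(b,u_R,v_R),\qquad f(u^+)=g(v^+)=1 .
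\end{equation}
In particular $\mathsf U(a,b,v)\approx g(v)\,\mathsf U(a,b,v^+)$. Separating $(a,v_L)$ from $(b,v_R)$ in the upper copy of $Q_{6k}$ gives
\[
\mathsf U(a,b,v)\approx g(v)\,\frac{\mathsf U\big(a,+,(v_L,+,+)\big)\ \mathsf U\big(+,b,(+,+,v_R)\big)}{\mathsf U(+,+,+)} .
\]
Insert \eqref{strip} in the definition of the two factors in the numerator. The first depends on $v_L$ only through $m_L$, and the second depends on $v_R$ only through $m_R$. So there are positive functions $\lambda$ and $\rho$ such that
\begin{align*}
\mathsf U(a,b,v)&\approx\sum_{u_L,u_R}\lambda(a,u_L)\,\rho(b,u_R)\,g(v)\,m_L(a,u_L,v_L)\,m_R(b,u_R,v_R)\\
&\approx\sum_{u_L,u_R}\lambda(a,u_L)\,\rho(b,u_R)\,\mathsf S(a,b,u^+,v).
\end{align*}
Multiplying by $\mathsf B$ and summing over $v$,
\[
Z(a,b)\approx\sum_{u_L,u_R}\lambda(a,u_L)\,\rho(b,u_R)\,\mathsf D(a,b,u^+).
\]
By \eqref{eqfactor} in the lower copy of $Q_{6k}$, $\mathsf D(a,b,u^+)$ is $\approx$ a function of $(a,u_L)$ times a function of $(b,u_R)$. Hence $Z(a,b)$ is $\approx$ a function of $a$ times a function of $b$, and its cross ratio is at most $C\,\Xi$. Therefore
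\[
\cc(8k,10k)\le C[\psi+\zeta(\alpha,2k)],
\]
and \eqref{aspect} concludes.
\end{proof}

\subsection{Choice of scales}

\begin{lemma}\label{dichotomy}
There is $C_0$ such that $\min(\gamma(n),\gamma^*(n))\le C_0$ for all $n\ge10$.
\end{lemma}

\begin{proof}
By \eqref{nearby} it is enough to treat $n\in\{10,10^2,\dots\}$. Let $\alpha_n$ be the least $\alpha<n$ with $\min(\zeta(\alpha,n),\zeta^*(\alpha,n))\ge3$, and let $\alpha_n=n$ if there is none. The sequence $\alpha_n$ is non-decreasing.

In one of the two models, primal or dual, we have $\P(\gk_e\le1)\ge1/2$. The set $I_0$ is attached by a single edge $e$, so $K\le2\gk_e$ and $\zeta(0,n)\le2+\log2<3$ in that model. Thus $\alpha_n\ge1$, and one of the two models has $\zeta(\alpha_n-1,n)<3$. By the second inequality in \eqref{cover}, it suffices to show that $\alpha_n\ge cn$.

Call $m$ \emph{regular} if $\alpha_m\le100\,\alpha_{m/10}$ and $\alpha_m\le m/100$. If $m$ is regular, the first inequality in \eqref{cover} shows that one model has $\zeta(\alpha_m,m/5)\le C$. The other model has $\zeta(\alpha_m,m)\ge3$. By Lemma \ref{glue},
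\begin{equation}\label{regular}
\min(\gamma(m),\gamma^*(m))\le C_4\qquad\text{for every regular }m .
\end{equation}

Let $i$ be a large integer. Suppose that $\alpha_n<10^{-2i}n$ for some $n$, and take the least such $n$. Then $n>10^{2i}$, and by minimality $\alpha_{10^{-i}n}>10^{-i}\alpha_n$. The $i$ ratios $\alpha_m/\alpha_{m/10}$, $m=10^{1-i}n,\dots,n$, are at least $1$ and have product less than $10^i$. So at least half of them are at most $100$. All these $m$ satisfy $\alpha_m\le\alpha_n\le m/100$, so at least $i/2$ of them are regular.

By \eqref{regular}, one of the two models has $\gamma(m)\le C_4$ for at least $i/4-1$ of these $m\le n/10$. For that model, \eqref{onearm} gives
\[
1-e^{-3}\le1-e^{-\zeta(\alpha_n,n)}\le\big(1-e^{-4C_4}\big)^{i/4-1}.
\]
This is false when $i$ is a large universal constant.
\end{proof}

\begin{proof}[Proof of Proposition \ref{rsw}(iii)]
We prove the contrapositive. Let $s>0$ be small and let $A$ be large in terms of $s$. Suppose that $n\ge A$ and $\gamma^*(n)>A$.

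By \eqref{nearby}, $\gamma^*(m)>C_0$ for all $m\in[sn,n]$. So $\gamma(m)\le C_0$ for these $m$, by Lemma \ref{dichotomy}. Take $\alpha=\lceil sn\rceil$. Then \eqref{onearm} gives $\zeta(\alpha,2\lfloor n/10\rfloor)\le Cs^c$, and \eqref{cover} gives $\zeta^*(\alpha,n)\ge csA$. By Lemma \ref{glue},
\[
\gamma(n)\le C\big[\psi(csA)+s^c\big].
\]
Since $\psi(x)\to0$ as $x\to\infty$, the right side is at most $\gep$ if we choose first $s$ and then $A$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AW} M. Aizenman and J. Wehr, \emph{Rounding effects of quenched randomness on first-order phase transitions}, Comm. Math. Phys. \textbf{130} (1990), 489--528.

\bibitem{BL} Q. Berger and H. Lacoin, \emph{The effect of disorder on the free-energy for the Random Walk Pinning Model: smoothing of the phase transition and low temperature asymptotics}, J. Stat. Phys. \textbf{142} (2011), 322--341.

\bibitem{BDG} M. Biskup, J. Ding and S. Goswami, \emph{Return probability and recurrence for the random walk driven by two-dimensional Gaussian free field}, Comm. Math. Phys. \textbf{373} (2020), 45--106.

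\bibitem{CdH} F. Caravenna and F. den Hollander, \emph{A general smoothing inequality for disordered polymers}, Electron. Commun. Probab. \textbf{18} (2013), no. 76.

\bibitem{CCFS1} J. T. Chayes, L. Chayes, D. S. Fisher and T. Spencer, \emph{Finite-size scaling and correlation lengths for disordered systems}, Phys. Rev. Lett. \textbf{57} (1986), 2999--3002.

\bibitem{CCFS2} J. T. Chayes, L. Chayes, D. S. Fisher and T. Spencer, \emph{Correlation length bounds for disordered Ising ferromagnets}, Comm. Math. Phys. \textbf{120} (1989), 501--523.

\bibitem{CS} L. Chayes and K. Shtengel, \emph{Critical behavior for 2D uniform and disordered ferromagnets at self-dual points}, Comm. Math. Phys. \textbf{204} (1999), 353--366.

\bibitem{DSS} J. Ding, J. Song and R. Sun, \emph{A new correlation inequality for Ising models with external fields}, Probab. Theory Related Fields \textbf{186} (2023), 477--492; arXiv:2107.09243.

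\bibitem{DD} Vik. S. Dotsenko and Vl. S. Dotsenko, \emph{Critical behaviour of the phase transition in the 2D Ising model with impurities}, Adv. Phys. \textbf{32} (1983), 129--172.

\bibitem{DM} H. Duminil-Copin and I. Manolescu, \emph{Planar random-cluster model: scaling relations}, Forum Math. Pi \textbf{10} (2022), e23.

\bibitem{GT} G. Giacomin and F. L. Toninelli, \emph{Smoothing effect of quenched disorder on polymer depinning transitions}, Comm. Math. Phys. \textbf{266} (2006), 1--16.

\bibitem{Gri} G. Grimmett, \emph{The Random-Cluster Model}, Springer, 2006.

\bibitem{Har} A. B. Harris, \emph{Effect of random defects on the critical behaviour of Ising models}, J. Phys. C \textbf{7} (1974), 1671--1692.

\bibitem{Mah} R. Mahfouf, \emph{The near critical random bond Ising model via embedding deformation}, arXiv:2509.08928.

\bibitem{Ons} L. Onsager, \emph{Crystal statistics. I. A two-dimensional model with an order-disorder transition}, Phys. Rev. \textbf{65} (1944), 117--149.

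\bibitem{OA1} OpenAI, \emph{Quenched SLE$_3$ limits for general weak random-bond Ising models}, preprint (2026), github.com/openai/math.

\bibitem{OA2} OpenAI, \emph{Logarithmic relative fluctuations in the weakly disordered planar Ising model}, preprint (2026), github.com/openai/math.

\bibitem{SS} O. Schramm and S. Smirnov, \emph{On the scaling limits of planar percolation}, with an appendix by C. Garban, Ann. Probab. \textbf{39} (2011), 1768--1814.

\bibitem{Tas} V. Tassion, \emph{Crossing probabilities for Voronoi percolation}, Ann. Probab. \textbf{44} (2016), 3385--3398.

\end{thebibliography}

\end{document}
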